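\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Qb}{\overline{\mathbb Q}}
\newcommand{\FF}{\mathbb F}
\newcommand{\fa}{\mathfrak a}
\newcommand{\cH}{\mathcal H}
\newcommand{\cP}{\mathcal P}
\newcommand{\cR}{\mathcal R}
\newcommand{\Teich}{\mathcal T(S)}
\newcommand{\Hit}{\mathrm{Hit}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\PSL}{\mathrm{PSL}}
\newcommand{\K}{\mathrm K}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}

\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\newtheorem{definition}[lemma]{Definition}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

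\begin{document}
\title{Thurston's generic stability theorem for limit cones}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston proved that the largest ratio of lengths between two hyperbolic surfaces is generically attained by a closed curve that stays optimal under perturbation. We extend this to limit cones. For every $n$, almost every supporting hyperplane of the limit cone of almost every $n$-tuple of closed hyperbolic surfaces touches it at a stable corner given by a closed curve. In the Hitchin components of rank two, both boundary rays of the limit cone are given by closed curves outside a closed set of Hausdorff codimension at least one. The main step shows that no aperiodic immersed lamination is stretched uniformly by all of Teichm\"uller space. Its proof uses non-archimedean analysis and Tsen's theorem.
\end{abstract}

\maketitle
\stepcounter{section}

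This paper describes the limit cone of a generic tuple of hyperbolic surfaces, and of a generic Hitchin representation in rank two.

Let $S$ be a closed oriented surface of genus at least $2$. A tuple $X=(X_1,\dots,X_n)$ of points of the Teichm\"uller space $\Teich$ assigns to each closed curve $\gamma$ the vector $\lambda(\gamma)\in\R^n$ of its lengths. The smallest closed cone containing these vectors is Benoist's \textit{limit cone} $\mathcal L_X$ \cite{Ben}. It is convex, so it is determined by the function
$$\K(X,a)=\sup_\gamma \frac{a_1\ell_{X_1}(\gamma)+\dots+a_n\ell_{X_n}(\gamma)}{\ell_{X_1}(\gamma)}\qquad (a\in\R^n).$$
For $n=2$ and $a=(0,1)$, the logarithm of $\K$ is Thurston's asymmetric distance, and the generic behavior is known.

\begin{theo}[Thurston, {\cite[Thm.~10.7]{Thu}}]\label{thm-thurston}
For $(X_1,X_2)$ outside a closed set of Hausdorff codimension $1$, one simple closed curve maximizes $\ell_{Y_2}/\ell_{Y_1}$ for all $(Y_1,Y_2)$ near $(X_1,X_2)$.
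\end{theo}

For $n\geq3$, limit cones have been computed only in special families. Nolte \cite{Nol} and Danciger--Gu\'eritaud--Kassel \cite{DGK} found open sets of pinched tuples whose cones are polyhedral, with vertices given by closed curves. Nolte presents these as instances of the stability in Thm.~\ref{thm-thurston}. The paper \cite{DGK} also gives strictly convex cones for the one-holed torus, and shows that certain \textit{azimuthal} supporting hyperplanes are approached by simple curves. In other directions there is no reduction to simple curves, and Thurston's proof, which takes place in the space of laminations, does not apply.

We show that stability is nevertheless generic for every $n$.

\subsection{Limit Cones}
Our main result is the following.

\begin{theo}[Generic Stability]\label{thm-main}
Let $n\geq2$. For $(X,a)$ outside a closed set of measure zero in $\Teich^n\times\R^n$, the supremum $\K(X,a)$ is attained by a closed curve that remains optimal on a neighborhood of $(X,a)$.
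\end{theo}

In particular, $\K$ is real-analytic on an open set of full measure. Call a ray of a convex cone a \textit{corner} if it lies in a nonempty open set of supporting hyperplanes.

\begin{cor}[Generic Cones]\label{cor-cones}
For almost every $X\in\Teich^n$, almost every supporting hyperplane of $\mathcal L_X$ meets it in a corner spanned by the length vector of a closed curve. The cone $\mathcal L_X$ is the closed convex hull of these corners.
\end{cor}

So a generic limit cone has all of its curvature at countably many closed curves, like Bousch's fish \cite{Bou}. This is the picture that Hunt--Ott \cite{HO} predicted for ergodic optimization; see \cite{Boc}. The general theorems of that subject \cite{Con,GSZ} perturb a potential in an infinite-dimensional space. Here only the finitely many moduli of the surfaces are available, and this is the source of the difficulty.

\subsection{Hitchin Representations}\label{ss-hitchin}
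Let $G$ be a connected split real semisimple group with trivial center, with Cartan subspace $\fa$, simple roots $\alpha_k$ and fundamental weights $\omega_k$. For $\rho$ in the Hitchin component $\Hit(G)$, let $\lambda_\rho(\gamma)\in\fa$ be the Jordan projection of $\rho(\gamma)$, and let $\mathcal L_\rho$ be the limit cone. The case $G=\PSL_2(\R)^n$ is the one above. In rank two we obtain the same codimension as Thurston.

\begin{theo}[Rank Two]\label{thm-rank-two}
Let $G$ be $\PSL_3(\R)$, $\mathrm{PSp}_4(\R)$ or the split form of $\mathrm G_2$. Outside a closed subset of $\Hit(G)$ of Hausdorff codimension at least $1$, each boundary ray of $\mathcal L_\rho$ is spanned by some $\lambda_\rho(\gamma)$, and $\gamma$ may be taken locally constant in $\rho$.
\end{theo}

The component $\Hit(\PSL_3(\R))$ parameterizes convex projective structures $\Omega/\pi_1S$ \cite{CG}. Guichard \cite{Gui} proved that the supremum of the $\alpha\in(1,2]$ for which $\partial\Omega$ is $C^\alpha$ equals $\inf_\gamma\frac{\alpha_1+\alpha_2}{\alpha_1}(\lambda_\rho(\gamma))$. This gives:

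\begin{cor}[H\"older Exponents]
Outside a closed set of convex projective structures of Hausdorff codimension at least $1$, Guichard's infimum is attained, and the optimal H\"older exponent of $\partial\Omega$ is a real-analytic function of the structure.
\end{cor}

Thms.~\ref{thm-main} and \ref{thm-rank-two} come from one statement for all $G$. Fix $\psi\in\fa^*$ that is positive on the open Weyl chamber, and put $\cP=\Hit(G)\times\fa^*$. For $p=(\rho,\phi)\in\cP$, set
$$\K_\gamma(p)=\frac{\phi(\lambda_\rho(\gamma))}{\psi(\lambda_\rho(\gamma))},\qquad \K(p)=\sup_\gamma\K_\gamma(p),\qquad \chi_p=\phi-\K(p)\psi=\sum_k c_k\omega_k .$$
The functional $\chi_p$ supports $\mathcal L_\rho$ along the face $\mathcal F_p=\mathcal L_\rho\cap\ker\chi_p$.

\begin{definition}
A parameter $p$ is {\rm stable} if $\K=\K_\gamma$ near $p$ for some $\gamma$. It is {\rm coherent}, with sign $\epsilon=\pm1$, if $\epsilon c_k>0$ whenever $\alpha_k(v)=\min_j\alpha_j(v)$ for some nonzero $v\in\mathcal F_p$.
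\end{definition}

For instance, $p$ is coherent if one simple root is strictly the smallest on $\mathcal F_p\setminus\{0\}$ and its coefficient is nonzero.

\begin{theo}[Coherent Parameters]\label{thm-coherent}
The coherent parameters that are not stable have Hausdorff codimension at least $1$ in $\cP$.
\end{theo}

\begin{remark}
We do not claim that the optimal curves are simple. In Thm.~\ref{thm-main} we obtain measure zero rather than codimension one, because that is all we prove about incoherent parameters. For simple groups of rank at least three, incoherent parameters are not treated.
\end{remark}

\subsection{Uniform stretching}
Call a compact invariant set $\Lambda$ of the geodesic flow \textit{ordered} if, among pairs of its leaves that run parallel for a long but finite time, either none cross or all cross. Geodesic laminations are ordered, but an ordered set may cross itself at definite angles. A minimal ordered set carries a finitely generated group $\cH$ of transverse cocycles, and each $X\in\Teich$ gives a nonzero length class $[\ell_X]\in\cH^*=\mathrm{Hom}(\cH,\R)$; see \S\ref{ss-iet}.

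\begin{theo}[No Uniform Stretching]\label{thm-rigid}
Let $\Lambda$ be a minimal ordered set that is not a closed orbit. Then the classes $[\ell_X]$, for $X\in\Teich$, do not all lie on one line.
\end{theo}

For embedded laminations this follows from shear coordinates \cite{Bon}. An immersed lamination cannot be sheared, and hyperbolic lengths of non-simple curves satisfy many identities, so another argument is needed.

\subsection{Remarks on Proofs}
The reduction to Thm.~\ref{thm-rigid} combines known ideas. Optimal sets are ordered because exchanging the ends of two leaves cannot improve the ratio. This is the crossing argument of Aubry--Mather theory, and the quantity we use is, up to normalization, the slack of \cite{DGK}. There are few ordered sets, by the count of Birman--Series \cite{BS}. As in \cite{Thu,Bou,GSZ}, each aperiodic one imposes an equation on the parameters for which it is optimal. Thm.~\ref{thm-rigid} says that the equation is not vacuous.

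The proof of Thm.~\ref{thm-rigid} is the new part. We continue a hypothetical uniform stretching analytically to a polynomial family of representations, and study the family over non-archimedean fields. (See \cite{DF} for another use of such fields for Lyapunov exponents.) As in gap labelling, finite generation of $\cH$ forces the region where $\Lambda$ is hyperbolic to have finitely many ends. Suppose the subgroup carrying $\Lambda$ were unbounded at an end. Then a curve that zigzags between the spikes of $\Lambda$ would have a trace violating the maximum principle. So the traces of this subgroup depend on only one parameter, and Tsen's theorem rules this out.

\subsection{Outline}
Section~\ref{s-basics} collects conventions and standard facts. Part I (\S\ref{s-order}--\ref{s-stable}) deduces all other results from Thm.~\ref{thm-rigid}. Part II (\S\ref{s-family}--\ref{s-end}) proves Thm.~\ref{thm-rigid}, and uses from Part I only \S\ref{ss-iet}.

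\section{Conventions and Fundamentals}\label{s-basics}

\subsection{Notational Conventions}
Write $\Gamma=\pi_1S$ and fix a hyperbolic metric on $S$. Geodesics in $\mathbb H^2$ are oriented and written $x=(x^-,x^+)$. Two geodesics are \textit{$R$-parallel} if they run within distance $1$ of each other, in the same direction, for time at least $R$. The \textit{leaves} of a compact invariant set in $T^1S$ are the geodesics that project into it. A minimal set is \textit{aperiodic} if it is not a closed orbit. A subset of a manifold is \textit{thin} if it has Hausdorff codimension at least $1$.

Let $h\in\fa$ be the vector with $\alpha_k(h)=1$ for all $k$. The Fuchsian point of $\Hit(G)$ associated to $X\in\Teich$ has $\lambda_\rho=\ell_X\,h$.

\subsection{Potentials}\label{ss-potentials}
Hitchin representations are Borel Anosov and have positive limit maps \cite{Lab,FG}. The contraction rates of the associated line bundles give a H\"older map $f_\rho:T^1S\to\fa$ with periods $\lambda_\rho(\gamma)$. Locally, it can be chosen to depend real-analytically on $\rho$ in a H\"older norm \cite[\S6]{BCLS}. The averages of $f_\rho$ against invariant probability measures lie in the open Weyl chamber, and $\mathcal L_\rho$ is the cone over them. In particular, the $\K_\gamma$ have locally uniformly bounded derivatives of each order, so $\K$ is continuous and locally semiconvex.

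We use the positive Liv\v sic theorem of Lopes--Thieullen \cite{LT}, in the form used in \cite[\S4]{GL}. \textit{A H\"older function with nonpositive periods has the same periods as a H\"older function $u\leq0$, whose exponent and norm are controlled by those of the original function.}

\begin{definition}
A nonempty compact invariant set is {\rm optimal} for $p=(\rho,\phi)$ if some H\"older function $u\leq0$ with the same periods as $\chi_p\circ f_\rho$ vanishes on it.
\end{definition}

Optimal sets exist, since $u$ vanishes on the support of any invariant measure whose average lies in $\mathcal F_p$. Conversely, every invariant probability measure on an optimal set has its average in $\mathcal F_p$.

\subsection{Slack}
For a H\"older function $f$ and geodesics $x,y$ with $x^\pm\neq y^\mp$, put
$$B_f(x,y)=\int_{(x^-,y^+)}f+\int_{(y^-,x^+)}f-\int_xf-\int_yf .$$
The four integrals are cut off along the same horocycles, which then shrink to the endpoints. By Liv\v sic's theorem, $B_f$ depends only on the periods of $f$. For $f=1$ and parallel geodesics, $B_1(x,y)$ is negative if they cross, zero if they share an endpoint, and positive otherwise.

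Write $B_\rho=B_{f_\rho}$. In the $k$-th fundamental representation, let $\langle\xi,\eta\rangle$ pair a covector defining the limit hyperplane at $\xi$ with a vector spanning the limit line at $\eta$. Then
\begin{equation}\label{eq-cross}
\omega_k(B_\rho(x,y))=\log\left|\frac{\langle x^-,y^+\rangle\langle y^-,x^+\rangle}{\langle x^-,x^+\rangle\langle y^-,y^+\rangle}\right| .
\end{equation}
Indeed, both sides are continuous, and on the axes of $g_1,g_2\in\Gamma$ both equal the limit of $\omega_k(\lambda_\rho(g_1^ng_2^n)-\lambda_\rho(g_1^n)-\lambda_\rho(g_2^n))$.

\subsection{Twisting}\label{ss-twist}
Let $\Lambda$ be an aperiodic minimal set. Separating curves fill $S$, so $\Lambda$ crosses a separating simple closed geodesic $\delta$. Write $\Gamma=\Gamma_1*_{\langle\delta\rangle}\Gamma_2$. By minimality, leaves cross lifts of $\delta$ at bounded intervals. So they are tracked at bounded distance by words $\cdots g_0g_1g_2\cdots$ whose letters come from a finite set $\mathcal E$ and lie alternately in $\Gamma_1\setminus\langle\delta\rangle$ and $\Gamma_2\setminus\langle\delta\rangle$.

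If $z$ commutes with $\rho(\delta)$, the \textit{twist} of $\rho$ by $z$ equals $\rho$ on $\Gamma_1$ and $z\rho z^{-1}$ on $\Gamma_2$. It sends such a word to
$$\cdots\rho(g_0)\,z\,\rho(g_1)\,z^{-1}\rho(g_2)\,z\cdots .$$
Suppose that $z^{\pm1}$ are scalar multiples of matrices $Z^\pm$ close to rank one projections $\pi^\pm$, and that $\pi^\mp\rho(g)\pi^\pm\neq0$ for all $g\in\mathcal E$. By the cone criterion, the product has a dominant line. This line, and its multiplier with the scalars removed, are H\"older in the word and holomorphic in $Z^\pm$, including at $Z^\pm=\pi^\pm$.

\medskip
\begin{center}\textsc{Part I: Optimizers}\end{center}

In \S\ref{s-order} we show that optimal sets of coherent parameters are ordered, and code ordered sets by interval exchanges. In \S\ref{s-stable} we use Thm.~\ref{thm-rigid} to exclude aperiodic optimizers, show that the remaining closed optimizers are stable, and verify coherence in the cases of the introduction.

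\section{Ordered Sets}\label{s-order}

\subsection{The sign of the slack}

\begin{lemma}[Size of Slack]\label{lem-size}
Let $x,y$ be $R$-parallel with no common endpoint, and let $v$ be the integral of $f_\rho$ over the part of $y$ within distance $1$ of $x$. For $R$ large, $\omega_k(B_\rho(x,y))$ has the sign of $B_1(x,y)$ and has modulus comparable to $e^{-\alpha_k(v)}$. The constants are locally uniform in $\rho$.
\end{lemma}

\begin{proof}
Put the limit flags at $y^+$ and $y^-$ in standard position, with highest weight vector $w$ and dual covector $w^*$. The flags at $x^+$ and $x^-$ are their images under a lower unipotent $n_-$ and an upper unipotent $n_+$. By \eqref{eq-cross}, $e^{-\omega_k(B_\rho(x,y))}=|\langle n_+w^*,n_-w\rangle|$.

Seen from the end of the parallel segment, the triple $(y^-,y^+,x^+)$ lies in a compact set modulo $\Gamma$. So in a frame normalized there, $n_-$ is bounded, and by positivity its simple root coordinates are bounded away from zero. The same holds for $n_+$ at the start of the segment. The two frames differ by $\exp(v+O(1))$.

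The weight $\omega_k-\alpha_k$ has multiplicity one, and all weights other than it and $\omega_k$ are lower. Hence $\langle n_+w^*,n_-w\rangle=1+b\,e^{-\alpha_k(v)}(1+o(1))$ as $R\to\infty$, with $|b|$ comparable to $1$. The sign of $b$ is determined by two simple root coordinates, which never vanish on $\Hit(G)$. So it may be computed at the reference Fuchsian point, where $B_\rho=B_1h$.
\end{proof}

\begin{lemma}[Domination]\label{lem-dom}
Let $p=(\rho,\phi)$ be coherent with sign $\epsilon$, and let $Z$ be optimal for $p$. There are $R>0$ and neighborhoods of $(\rho,\chi_p)$ and $Z$ with the following property. If $(\rho',\chi')$ lies in the first neighborhood, $y$ projects into the second, and $x$ is $R$-parallel to $y$, then $\chi'(B_{\rho'}(x,y))$ has the sign of $\epsilon B_1(x,y)$.
\end{lemma}

\begin{proof}
Both quantities vanish if $x$ and $y$ share an endpoint. Otherwise take a sequence of counterexamples with $R\to\infty$ and shrinking neighborhoods. The averages of $f_{\rho'}$ over the parallel segments subconverge to a nonzero $v\in\mathcal F_p$. Expand $\chi'$ in fundamental weights. By Lemma~\ref{lem-size}, the terms with $\alpha_k(v)$ minimal all have the sign of $\epsilon B_1(x,y)$, and they are exponentially larger than the others. This is a contradiction.
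\end{proof}

For two leaves of an optimal set, $\chi_p(B_\rho(x,y))=B_u(x,y)\leq0$, because $u\leq0$ and $u$ vanishes on $x$ and $y$. So Lemma~\ref{lem-dom} gives
\begin{equation}\label{eq-order}
\epsilon B_1(x,y)\leq0\qquad\text{for all $R$-parallel leaves $x,y$ of $Z$.}
\end{equation}
That is, $Z$ is ordered. The same holds, with the same $R$, for sets near $Z$ that are optimal for parameters near $p$.

\subsection{Interval exchanges}\label{ss-iet}
Let $\Lambda$ be an aperiodic minimal set satisfying \eqref{eq-order}. Take a small disc in $T^1\mathbb H^2$ transverse to the flow. By \eqref{eq-order}, the leaves through the disc can be totally ordered so that $x^+$ moves counterclockwise and $x^-$ moves monotonically, in a direction determined by $\epsilon$. Since $\Lambda\neq T^1S$, the set of endpoints of leaves has empty interior. So the leaves through the disc form a totally disconnected set. Choose a clopen interval $\Sigma$ of them in the interior of the disc. It is a Cantor set.

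The first return map $T:\Sigma\to\Sigma$ is a minimal homeomorphism. As geodesics, $Tx=\tau(x)x$ for a locally constant map $\tau:\Sigma\to\Gamma$. Write $T^nx=\tau_n(x)x$ for $n\in\Z$. Since $\Gamma$ preserves orientation, $\Sigma$ splits into finitely many clopen intervals $\Sigma_a$ such that $\tau$ is constant on $\Sigma_a$ and $T$ maps $\Sigma_a$ increasingly onto an interval. The \textit{type} of this coding consists of the orders of the $\Sigma_a$ and of the $T\Sigma_a$, together with the values of $\tau$. There are countably many types.

A \textit{cylinder of depth $n$} is specified by the $\Sigma_a$ visited at times $-n,\dots,n$. Cylinders are intervals, there are $O(n)$ of depth $n$, and their diameters decay exponentially. They are the edges of a strongly connected directed graph whose vertices are the itineraries of length $2n$. A directed loop $w$ in this graph is \textit{short} if its length is at most three times the number of edges. Each loop spells out a closed curve $\gamma_w$, whose geodesic is exponentially close to $\Lambda$ as a function of $n$.

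Let $\cH$ be the group of $T$-invariant finitely additive $\Z$-valued functions on the clopen subsets of $\Sigma$. These are the analogues of Bonahon's transverse cocycles \cite{Bon}.

\begin{lemma}[Transverse Cocycles]\label{lem-iet}\
\begin{enumerate}
\item $\cH$ is finitely generated, and $\cH\otimes\R$ contains the invariant measures. A locally constant real function annihilated by $\cH$ has the form $b\circ T-b$ with $b$ locally constant.
\item Each $D\in\cH$ is $O(n)$ on cylinders of depth $n$. On these cylinders it equals an integer combination $\sum e_ww$ of short loops with $\sum|e_w|=O(n^2)$.
\item The total number of short loops of depth $n$, over all codings of a given type, is bounded by a polynomial in $n$.
\end{enumerate}
\end{lemma}

\begin{proof}
A \textit{gap} is a pair $x<x'$ in $\Sigma$ with no point between them. Work with locally constant integer functions modulo coboundaries, and let $[I]$ be the class of the indicator of the part of $\Sigma$ to the left of a gap $I$. If $I$ lies inside some $\Sigma_a$, then $TI$ is a gap and $[TI]-[I]$ is a combination of the classes $[\Sigma_b]$ with coefficients $0,\pm1$. If $I$ separates two of the $\Sigma_b$, or two of the $T\Sigma_b$, then $[I]$ is itself such a combination. The gaps bounding a cylinder of depth $n$ are at most $n$ steps from one of these. So the $[\Sigma_b]$ generate, and a cylinder of depth $n$ has coefficients $O(n)$. This proves (1) and the first claim of (2).

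By invariance, $D$ is a circulation on the graph. Choose shortest directed paths from a base vertex to each vertex, and back. Each edge, and each vertex, then determines a short loop through the base vertex. The circulation $D$ is the sum over edges $U$ of $D(U)$ times the difference of the loops of $U$ and of its terminal vertex. This proves (2).

An invariant probability measure on $\Sigma$ has full support and no atoms. Its distribution function conjugates $T$, outside a countable set, to an interval exchange of $[0,1]$ with the given permutation. An itinerary of length $n$ is determined by the signs of linear forms in the starting point and the interval lengths, with integer coefficients $O(n)$. Polynomially many hyperplanes in a fixed dimension have polynomially many cells. A short loop is a concatenation of boundedly many such itineraries, which proves (3).
\end{proof}

For a H\"older function $u$ on $\Sigma$, put $D(u)=\lim_n\sum_UD(U)u(x_U)$, where $U$ runs over the cylinders of depth $n$ and $x_U\in U$. The limit exists by (2). It defines a class $[u]\in\cH^*$ that depends continuously and linearly on $u$. Applying this to the integral of $f_\rho$ between returns defines
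\begin{equation}\label{eq-period}
\lambda_\rho(D)=\lim_{n\to\infty}\sum_we_w\lambda_\rho(\gamma_w).
\end{equation}
This is analytic in $\rho$, and the convergence holds with all derivatives. The class $[\ell_X]$ is defined in the same way. It is positive on invariant measures, hence nonzero.

\section{Stability}\label{s-stable}

\subsection{Aperiodic optimizers}

\begin{lemma}[Small Values]\label{lem-small}
Let $\mathcal A_n$ be sets of smooth functions on a closed cube in $\R^N$. Suppose that $\#\mathcal A_n$, and the derivatives of each fixed order, are bounded by polynomials in $n$. Then for $p$ outside a thin set, whenever $\Phi_n\in\mathcal A_n$ and $\Phi_n(p)$ decays exponentially, so does each partial derivative of $\Phi_n$ at $p$.
\end{lemma}

\begin{proof}
By induction it suffices to treat first derivatives. For $0<2\eta<c$, let $E_n(c,\eta)$ be the set where some $\Phi\in\mathcal A_n$ has $|\Phi|\leq e^{-cn}$ and $|\nabla\Phi|\geq e^{-\eta n}$. For large $n$, on a cube of side $e^{-2\eta n}$ containing such a point, one partial derivative of $\Phi$ has modulus at least a constant times $e^{-\eta n}$. Hence $E_n(c,\eta)$ is covered by $e^{C\eta n}e^{(N-1)cn}$ balls of radius $e^{-cn}$, with $C=C(N)$. So $\limsup_nE_n(c,\eta)$ has dimension at most $N-1+C\eta/c$. The set $\bigcup_c\bigcap_\eta\limsup_nE_n(c,\eta)$, over rational $c$ and $\eta$, is thin and has the required property.
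\end{proof}

\begin{proposition}[Closed Optimizers]\label{prop-closed}
There is a thin set $E_1\subset\cP$ such that, for coherent $p\notin E_1$, every minimal set that is optimal for $p$ is a closed orbit.
\end{proposition}

\begin{proof}
For each type, and in countably many charts of $\cP$, apply Lemma~\ref{lem-small} to the functions
$$\Phi_{w,w'}(\rho,\phi)=\phi(\lambda_\rho(\gamma_w))\,\psi(\lambda_\rho(\gamma_{w'}))-\phi(\lambda_\rho(\gamma_{w'}))\,\psi(\lambda_\rho(\gamma_w)),$$
where $w,w'$ are short loops of depth $n$. Let $E_1$ be the union of the exceptional sets.

Suppose that $\Lambda$ is aperiodic, minimal and optimal for a coherent $p\notin E_1$. The value $\Phi_{w,w'}(p)$ is unchanged if $\phi$ is replaced by $\chi_p$. Since $u$ is H\"older and vanishes on $\Lambda$, this value is exponentially small for the short loops of $\Lambda$. Hence so are all derivatives at $p$. By \eqref{eq-period}, the analytic function $(\phi\circ\lambda_\rho)\wedge(\psi\circ\lambda_\rho)$ from $\cP$ to $\wedge^2\cH^*$ vanishes to infinite order at $p$, so it vanishes identically. Thus $\lambda_\rho:\cH\to\fa$ has rank one for every $\rho\in\Hit(G)$.

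For $G=\PSL_2(\R)^n$ this already contradicts Thm.~\ref{thm-rigid}. In general, coherence gives $h\notin\mathcal F_p$: otherwise all $\epsilon c_k$ would be positive and $\chi_p(h)\neq0$. Evaluating on an invariant measure of $\Lambda$, we find $\phi_0\in\fa^*$ with $\phi_0(h)=0$ such that $\phi_0\circ\lambda_\rho\in\cH^*$ is nonzero for one $\rho$, and hence for a dense set of $\rho$.

Now take any $\rho$, conjugated so that $\rho(\delta)$ lies in the exponential of the Weyl chamber. Let $\rho_t$ be its twist by $\exp(th)$. In the $k$-th fundamental representation, $e^{-t\omega_k(h)}\exp(\pm th)$ is a polynomial in $e^{-t}$ whose constant term is a rank one projection. Transversality of the limit map gives the hypothesis of \S\ref{ss-twist}. Therefore
$$\lambda_{\rho_t}=t\,i_\delta\,h+\Psi(e^{-t}),$$
where $\Psi$ is analytic at $0$ and the nonzero class $i_\delta\in\cH^*$ counts crossings with $\delta$. Since $\lambda_{\rho_t}$ has rank one,
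$$t\,\psi(h)\,(\phi_0\Psi)\wedge i_\delta+(\phi_0\Psi)\wedge(\psi\Psi)=0 .$$
As $t$ is not meromorphic in $e^{-t}$, the first term vanishes. So $\phi_0\circ\lambda_{\rho_t}\in\R i_\delta$ for large $t$, and by analyticity for $t=0$. Rank one now gives $\psi\circ\lambda_\rho\in\R i_\delta$ for a dense set of $\rho$, hence for all $\rho$. On the Fuchsian locus this contradicts Thm.~\ref{thm-rigid}.
\end{proof}

\subsection{Closed optimizers are stable}

\begin{proof}[Proof of Thm.~\ref{thm-coherent}]
Consider all finite sums $V_\rho$ of vectors $\lambda_\rho(g)$ and $B_\rho(x,y)$, where the endpoints of $x$ and $y$ are fixed points of elements of $\Gamma$. The functions $(\phi-\K_\gamma\psi)(V_\rho)$ form a countable family of analytic functions on $\cP$. Let $E_2$ be the union of the zero sets of those that are not identically zero. It is thin.

Let $p\notin E_1\cup E_2$ be coherent with sign $\epsilon$. By Prop.~\ref{prop-closed}, some closed curve $\gamma$ is optimal at $p$. Since $p\notin E_2$, all such curves have the same function $\K_\gamma$. Suppose for contradiction that $\K(p_j)>\K_\gamma(p_j)$ for a sequence $p_j=(\rho_j,\phi_j)\to p$.

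Choose functions $u_j\leq0$ for $p_j$ with bounded H\"older norms, as in \S\ref{ss-potentials}, and minimal sets $\Lambda_j$ on which they vanish. Along a subsequence, $u_j\to u$ and $\Lambda_j\to Z$ in the Hausdorff topology. Then $Z$ is optimal for $p$, so its minimal subsets are closed orbits. No $\Lambda_j$ is one of these, since $\K(p_j)>\K_\gamma(p_j)$. For large $j$, both $Z$ and $\Lambda_j$ satisfy \eqref{eq-order}.

\textit{Step 1: passing near a closed leaf.} Let $y$ be the axis of $g\in\Gamma$, and let $x$ be $R'$-parallel to $y$ with no common endpoint, where $R'$ is large in terms of $R$ and $g$. Then $x$ and $gx$ are $R$-parallel, and
\begin{equation}\label{eq-opposite}
B_1(x,y)\,B_1(x,gx)<0 .
\end{equation}
Indeed, normalizing $y=(0,\infty)$ and $g$ to a dilation shows that $x$ crosses exactly one of $y$ and $gx$.

By \eqref{eq-order} and \eqref{eq-opposite}, a leaf of $Z$ that is $R'$-parallel to a closed leaf of $Z$ shares an endpoint with it. So closed orbits of $Z$ cannot accumulate on a closed orbit. Every Hausdorff limit of them contains one, so they are finite in number. Fix one $R'$ for all of them.

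Likewise, $\epsilon B_1(x,y)>0$ whenever a leaf $x$ of $\Lambda_j$ is $R'$-parallel to a closed leaf $y$ of $Z$. The set $\Lambda_j$ is at positive distance from the closed orbits of $Z$. So the closing lemma gives closed geodesics $w_j$ converging to $Z$, with $\K_{w_j}(p_j)>\K_\gamma(p_j)$, whose leaves have this same property with $10R'$ in place of $R'$.

\textit{Step 2: comparison with a cycle in $Z$.} Let $x$ be the axis of $w_j$. List in order the closed leaves $y_i$ of $Z$ to which $x$ is $10R'$-parallel, so that $y_{i+N}=w_jy_i$ for some $N$. The parallel segments leave spaces of uniformly bounded length, since all minimal subsets of $Z$ are closed orbits. Their overlaps are uniformly bounded, since distinct closed leaves are not $R'$-parallel. So the pairs $(y_i,y_{i+1})$ lie in finitely many $\Gamma$-orbits.

Normalize such a pair. Any limit of $x$ as $j\to\infty$ is a leaf of $Z$ that leaves $y_i$ and then follows $y_{i+1}$. By Step 1 it is $(y_i^-,y_{i+1}^+)$. Hence for large $j$ and all $i$, the geodesic $(y_i^-,y_{i+1}^+)$ is a leaf of $Z$, and $x^-$ is close to $y_i^-$ in this normalization. It follows that $x_i=(y_i^-,x^+)$ is $R$-parallel to $y_{i+1}$, with $\epsilon B_1(x_i,y_{i+1})>0$. Put
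$$V_\rho=\lambda_\rho(w_j)+\sum_{i=1}^NB_\rho(x_i,y_{i+1}).$$

Since $u$ vanishes on $Z$, we have $B_u(x_i,y_{i+1})=\int_{x_{i+1}}u-\int_{x_i}u$, with both integrals cut off at the same horocycle about $x^+$. As $x_{N+1}=w_jx_1$, these terms sum to minus the period of $u$ on $w_j$. So $(\phi-\K_\gamma\psi)(V_\rho)$ vanishes at $p$, and hence identically.

Evaluate this function at $p_j$. The functionals $\chi'=\phi_j-\K_\gamma(p_j)\psi$ tend to $\chi_p$, so Lemma~\ref{lem-dom} gives $\chi'(B_{\rho_j}(x_i,y_{i+1}))>0$ for all $i$. Thus $\chi'(\lambda_{\rho_j}(w_j))<0$, contradicting the choice of $w_j$.
\end{proof}

\subsection{Coherence}
Stability is an open condition, so the exceptional sets below are closed.

\begin{proof}[Proof of Thm.~\ref{thm-main}]
Take $G=\PSL_2(\R)^n$, with $\psi$ the first length. Then $\alpha_k=2\omega_k$ is the $k$-th length. By Thm.~\ref{thm-coherent}, it suffices to show that almost every $p=(X,a)$ is coherent.

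The coefficients of $\chi_p$ are proportional to $a_1-\K,a_2,\dots,a_n$. They are nonzero almost everywhere, since $\K$ is strictly increasing in $a_2$. Where $\K$ is differentiable, $\mathcal F_p$ is the ray through $v=\partial_a\K$. It remains to show that the set $E$ where $v_i=v_j$ is null for $i\neq j$.

Suppose not, and let $e=\partial_{a_i}-\partial_{a_j}$, so that $e\K=0$ on $E$. By Alexandrov's theorem, there is a density point $p\in E$ with $X_i\neq X_j$ at which the gradient of $\K$ is differentiable. There, $\mathrm{Hess}\,\K(e,\cdot)=0$.

Let $\mu$ be an invariant measure attaining $\K(p)$, and let $\K_\mu\leq\K$ be its ratio function. The Hessian of $\K-\K_\mu$ at $p$ is positive semidefinite. It vanishes on $(e,e)$ because $\K_\mu$ is linear in $a$. So it vanishes on $(e,\cdot)$, and $\mathrm{Hess}\,\K_\mu(e,\cdot)=0$. Now
$$e\K_\mu=\frac{\ell_{X_i}(\mu)-\ell_{X_j}(\mu)}{\ell_{X_1}(\mu)},$$
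and the numerator vanishes at $p$. Hence $X_i$ and $X_j$ are both critical points of the length of $\mu$ on $\Teich$.

Wolf \cite{Wol} bounds the Weil--Petersson Hessian of $\ell(\gamma)$, in the direction of a quadratic differential $q$, below by a positive multiple of $\int_\gamma\|q\|^2$. Passing to limits, the length of $\mu$ is strictly convex along Weil--Petersson geodesics. So $X_i=X_j$, a contradiction.
\end{proof}

\begin{proof}[Proof of Cor.~\ref{cor-cones}]
By Fubini's theorem, for almost every $X$ and almost every $a$, the function $\K(X,\cdot)$ agrees near $a$ with a linear function $\K_\gamma(X,\cdot)$. This says that $\lambda(\gamma)$ spans a corner. A support function is determined by its values on a dense set, which gives the last claim.
\end{proof}

\begin{proof}[Proof of Thm.~\ref{thm-rank-two}]
These representations are Hitchin in $\PSL_d(\R)$ for $d=3,4,7$ respectively, so both $\alpha_1\circ\lambda_\rho$ and $\alpha_2\circ\lambda_\rho$ have entropy $1$ \cite{PS}. Suppose one of them dominates the other. Then their potentials may be chosen to differ by a nonnegative H\"older function (\S\ref{ss-potentials}). Equilibrium states have full support, so equality of entropies forces this function to vanish.

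Thus, outside the proper analytic subset where $\alpha_1\circ\lambda_\rho=\alpha_2\circ\lambda_\rho$, the vector $h$ is interior to $\mathcal L_\rho$. For $\phi\notin\R\psi$, the face $\mathcal F_p$ is then a boundary ray, on which $\alpha_1\neq\alpha_2$. Both coefficients of $\chi_p$ are nonzero, since $\omega_1$ and $\omega_2$ are positive on this ray. So $p$ is coherent. Stability of $(\rho,\phi)$ depends only on $\rho$ and on the side of $\R\psi$ containing $\phi$, so Thm.~\ref{thm-coherent} gives the claim.
\end{proof}

\medskip
\begin{center}\textsc{Part II: Uniform Stretching}\end{center}

We now prove Thm.~\ref{thm-rigid}. Keep the notation of \S\ref{ss-iet}, and assume for contradiction that all classes $[\ell_X]$ lie on one line $\R c\subset\cH^*$.

In \S\ref{s-family} we transfer this assumption to a polynomial family of representations. In \S\ref{s-annuli} we show that, for every discrete valuation of the coefficients, a fixed nonabelian subgroup has bounded traces where hyperbolicity ends. In \S\ref{s-end} we derive the contradiction.

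\section{A Polynomial Family}\label{s-family}

\subsection{Spikes and crowns}
A gap $I$ inside some $\Sigma_a$ is followed by the gap $TI$. This arranges the gaps in chains. A chain can end only between two of the $\Sigma_a$, and can begin only between two of the $T\Sigma_a$. No chain is bi-infinite, since itineraries separate points. So there are finitely many chains.

Call the infinite chains \textit{spikes}. A \textit{forward} spike has the form $(T^nI)_{n\geq0}$, and the two sides of each of its gaps share their forward endpoint. \textit{Backward} spikes are defined symmetrically. All but finitely many gaps lie in spikes, and by minimality each spike is dense in $\Sigma$.

Form the graph whose vertices are the endpoints of leaves and whose edges are the unoriented leaves. A \textit{crown} is a component that contains a side of a gap.

\begin{lemma}[Crowns]\label{lem-crown}
There are finitely many crowns modulo $\Gamma$. Each is a finite cycle, or a bi-infinite line translated by an element of $\Gamma$.
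\end{lemma}

\begin{proof}
Two leaves with the same forward endpoint are asymptotic. So they eventually pass through the same translates of the $\Sigma_a$. This gives points $x<x'$ for which the intervals $T^n[x,x']$ shrink in diameter. An invariant measure has full support and no atoms, so $(x,x')$ is a gap, and it lies in a forward spike. Three such leaves would give an isolated point of $\Sigma$. The same applies to backward endpoints.

If a point is both a forward and a backward endpoint, then minimality makes $\Lambda$ invariant under reversal, and all edges at that point may be oriented towards it. So every vertex has valence at most $2$, and there are finitely many orbits of vertices of valence $2$.

The maps $T^{\pm1}$ preserve the property of being isolated from one side. So if $x$ is a side of a gap, then so is $T^nx$ for all large $|n|$. These gaps eventually form a forward spike as $n\to+\infty$ and a backward spike as $n\to-\infty$. Thus both endpoints of $x$ have valence $2$, and so do all vertices of a crown. In an infinite crown, two vertices with their outgoing edges are related by an element of $\Gamma$, and this element translates the crown.
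\end{proof}

List the vertices of a crown as $(p_i)_{i\in\Z}$, with $p_{i+N}=gp_i$. Either the $p_i$ are distinct, or $g=1$ and $N\geq3$ is the length of the cycle. The geodesics $(p_i,p_j)$ with $p_i\neq p_j$ and $|i-j|\leq N+1$ are the \textit{diagonals}. They are finite in number modulo $\Gamma$, and their ends are asymptotic to leaves. So we may enlarge the finite set $\mathcal E$ of \S\ref{ss-twist} to code the diagonals as well.

\subsection{A free quotient}
Let $\rho:\Gamma\to\SL_2(k)$ be a representation over a complete valued field. Put $A_n(x)=\rho(\tau_n(x))$ and $A=A_1$. Call $\rho$ \textit{hyperbolic} if $\|A_n(x)\|$ grows exponentially, uniformly in $x\in\Sigma$. Equivalently, $A$ has a continuous invariant splitting into an expanded and a contracted line. By the cone criterion this is an open condition, and the lines vary analytically with $\rho$.

For hyperbolic $\rho$ and an endpoint $p$ of a leaf, let $\xi(p)$ be the line of vectors $v$ such that $\rho(g_n)^{-1}v\to0$ as $g_n\to p$ along a geodesic ray. The map $\xi$ is equivariant. The expanded and contracted lines at $x$ are $\xi(x^-)$ and $\xi(x^+)$.

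A continuous generator $v(x)$ of $\xi(x^-)$ defines a \textit{multiplier} $m$ by $A(x)v(x)=m(x)v(Tx)$. Over $\C$ we take $v$ H\"older. Then $[\log|m|]\in\cH^*$ is independent of $v$ and pluriharmonic in $\rho$. It equals $\frac12[\ell_X]$ when $\rho$ uniformizes $X$.

Let $\FF$ be the free group on two generators.

\begin{lemma}[Free Quotient]\label{lem-free}
There is a homomorphism $\varphi:\Gamma\to\FF$ that sends leaves and diagonals to uniform quasi-geodesics, such that $j\circ\varphi$ has $[\log|m|]\in\R c$ for every Schottky representation $j:\FF\to\SL_2(\C)$.
\end{lemma}

\begin{proof}
Near a Fuchsian representation, $[\log(\pm m)]\wedge c$ is holomorphic and vanishes at real points. So it vanishes nearby. By continuation, $[\log|m|]\in\R c$ near every path of irreducible hyperbolic representations that starts at a Fuchsian one.

Let $O\subset\mathrm{Hom}(\Gamma,\SL_2(\C))$ be defined by $\tr\rho(\delta)\neq\pm2$ and $\tr\rho([g,\delta])\neq2$ for all $g\in\mathcal E$. The second condition says that $\rho(g)$ preserves neither eigenline of $\rho(\delta)$. The representation variety is irreducible \cite{RBC}, so $O$ is connected. Surface groups are fully residually free \cite{Bau}, so some $\varphi_0:\Gamma\to\FF$ kills none of these commutators. For a Schottky representation $j_0$, we then have $j_0\varphi_0\in O$.

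Join a Fuchsian representation to $j_0\varphi_0$ by a path in $O$, and diagonalize $\rho(\delta)$ continuously along it. By \S\ref{ss-twist}, when $|s|$ is large, the twists of these representations by $\diag(s,s^{-1})$ grow uniformly exponentially along leaves and diagonals. At the start of the path, the twists with $s>0$ are Fuchsian. At its end, a suitable large $s$ gives $j_0\varphi$, where $\varphi$ is $\varphi_0$ composed with a high power of the Dehn twist about $\delta$.

So $\varphi$ sends leaves and diagonals to uniform quasi-geodesics, and $j\varphi$ is hyperbolic for every Schottky $j$. The conclusion holds for $j$ near $j_0$. Schottky space is connected up to the signs of the generators, which do not affect $|m|$. So it holds for all $j$.
\end{proof}

\subsection{The family}
Let $b_1,b_2$ be generic matrices of determinant $1$, and let $n_1,n_2$ be generic nilpotent matrices, all independent over $\Qb$. Let $k_0$ be the field generated over $\Qb$ by their entries. Send the generators of $\FF$ to $b_i(1+sn_i)$, and compose with $\varphi$ to get
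$$\rho:\Gamma\to\SL_2(k_0[s]).$$

The generators and their inverses have degree one in $s$. Their leading coefficients have rank one, and the product of two of these is nonzero unless the letters are mutually inverse. So over any complete valued extension of $k_0$, and for $|s|$ large, norms of reduced words grow exponentially. Hence $\rho$ is hyperbolic there, and $\xi$ separates the ends of each diagonal.

The line $\xi(x^-)$ is a convergent power series in $1/s$. Each coefficient lies in $k_0$ and depends on finitely many letters of a reduced word. Normalize $v(x)$ by setting a coordinate equal to $1$, with the coordinate locally constant in $x$. Then
$$m(x)=s^{L(x)}\sum_{i\geq0}m_i(x)s^{-i},\qquad m_0(x)\neq0,$$
where $L:\Sigma\to\Z$ and $m_i:\Sigma\to k_0$ are locally constant and independent of the valuation. The Birkhoff sums $L_n$ of $L$ grow linearly, so $[L]\neq0$.

For $D\in\cH$, define $m^D=\lim_n\prod_Um(x_U)^{D(U)}$, over the cylinders of depth $n$. The exponents are integers, so the limit exists in $k_0((1/s))$, and at every non-archimedean hyperbolic point. It is independent of $v$, because $D$ is invariant.

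\begin{lemma}[Constant Periods]\label{lem-const}
If $D(L)=0$, then $m^D\in\Qb^\times$.
\end{lemma}

\begin{proof}
Embed $k_0$ in $\C$ over $\Qb$. For $|s|$ large, the representation of $\FF$ is Schottky. So $[\log|m|]=[L]\log|s|+O(1)$ lies in $\R c$, and therefore $\R c=\R[L]$. Hence the convergent series $m^D$ has modulus $1$ for all large $|s|$, and it is constant. This constant is an element of $k_0$ of modulus $1$ under every such embedding, so it is algebraic.
\end{proof}

Fix $D_1\in\cH$ with $d=D_1(L)>0$, and put $Q=m^{D_1}$. This is a Laurent series of degree $d$.

Discard finitely many gaps from the start of each spike, so that $L$ agrees on the two sides of every remaining gap. Choose a clopen interval $\Sigma'\subset\Sigma$ all of whose gaps lie in these shortened spikes. Let $H\leq\Gamma$ be generated by the $\tau_n(x)$ with $x,T^nx\in\Sigma'$. The sides of a gap in $\Sigma'$ have three endpoints, whose images are distinct points of the limit set of $\varphi(H)$. So $\varphi(H)$ is nonabelian.

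\section{Non-Archimedean Annuli}\label{s-annuli}

Fix a discrete valuation on $k_0$ that is trivial on $\Qb$, and let $k$ be the completion. We let $s$ range over the Berkovich affine line over a completed algebraic closure of $k$; see \cite{BR}. This space is a tree. Each point is joined to $\infty$ by a unique ray of discs, which we parameterize by log radius. For a polynomial $P$, the function $\log|P|$ is convex and nondecreasing along each such ray.

\subsection{The ends of hyperbolicity}
Let $W$ be the unbounded component of the open set of points at which $\rho$ is hyperbolic. Each $m^D$ is an invertible analytic function on $W$. By the identity theorem, Lemma~\ref{lem-const} holds throughout $W$. Put $\Theta=\frac1d\log|Q|$. By Lemma~\ref{lem-iet}(1), at each point of $W$,
\begin{equation}\label{eq-trop}
\log|m|=\Theta L+b\circ T-b
\end{equation}
for a locally constant function $b$ on $\Sigma$. In particular $\Theta=\lim_n\log\|A_n(x)\|/L_n(x)$. So $\Theta$ is positive, and it is convex and nondecreasing along rays. Its slopes lie in $\frac1d\Z$.

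\begin{lemma}[Finitely Many Ends]\label{lem-ends}
$W$ is the complement of a finite, nonempty union of disjoint closed discs. For each of these discs, after a finite extension of $k$, there is an affine coordinate $z$ over $k$ in which the disc is $|z|\leq1$. Moreover, $\Theta=\kappa t$ at radius $e^t$ for all small $t>0$, where $\kappa>0$.
\end{lemma}

\begin{proof}
The boundary of $W$ is nonempty, since otherwise $1/Q$ would be a nonconstant analytic function on the projective line. Let $\zeta$ be a boundary point. Then $\rho$ is not hyperbolic at $\zeta$, and the open ray from $\zeta$ lies in $W$. Since its slopes are monotone and discrete, $\Theta$ is affine on an initial segment of this ray. Let $\Theta_0\geq0$ be its limit at $\zeta$.

Pick two points of that segment. If $T^nx$ is close enough to $x$ and $n$ is large, then \eqref{eq-trop} and the ultrametric inequality give $\log|\tr A_n(x)|=\Theta L_n(x)$ at both points. By convexity, $\log|\tr A_n(x)|\geq\Theta_0L_n(x)$ at $\zeta$. By minimality, such times $n$ occur with uniformly bounded gaps. If $\Theta_0>0$, then $\rho$ would be hyperbolic at $\zeta$. So $\Theta_0=0$, and the slope on the segment is at least $1/d$.

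The function $\Theta$ is harmonic, so its slopes add where rays merge. Near $\infty$ its slope is $1$. So $W$ has at most $d$ boundary points.

After a finite extension of $k$, each boundary point $\zeta$ is Galois invariant, as are the discs on its ray. The residue characteristic is $0$, so averaging conjugates gives a point of $k$ in each of these discs. Since $k$ is complete and discretely valued, the discs have a common point in $k$. Thus $\zeta$ is a disc centered in $k$. Its radius is positive because the slope is positive. Since $|Q|\to1$ at $\zeta$, a power of the radius lies in $|k^\times|$. A further finite extension gives the coordinate $z$.
\end{proof}

The rest of this section proves the following.

\begin{proposition}[Bounded Traces]\label{prop-bounded}
For all $g\in H$, we have $|\tr\rho(g)|\leq1$ at every boundary point of $W$.
\end{proposition}

\subsection{Crowns are bounded}
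Fix one of the discs, and write $|\cdot|_t$ for the norm at radius $e^t$. Let $\cR$ be the Robba ring of germs of analytic functions over $k$ on the annuli $1<|z|<e^{t_0}$. We use two standard facts, which rely on $k$ being discretely valued \cite{Laz}, \cite[\S1.1]{Ked}.
\begin{enumerate}
\item Line bundles on these annuli are trivial.
\item A nonzero $f\in\cR$ is either a unit, in which case $\log|f|_t$ is affine for small $t$, or satisfies $|f|_t\to\infty$ as $t\to0$.
\end{enumerate}
Call $f$ \textit{bounded} if it is zero or a unit. Bounded elements form a subring that contains the polynomials.

By (1), each $\xi(p)$ has a nowhere vanishing generator $e(p)\in\cR^2$. If $(p,p')$ is a leaf, then $\det(e(p),e(p'))$ is a unit. If it is a diagonal, then this determinant is nonzero, by the identity theorem on $W$. The next argument is ear-cutting, as for Conway--Coxeter friezes.

\begin{lemma}[Ears]\label{lem-ears}
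For every crown, all determinants $\det(e(p_i),e(p_j))$ are bounded.
\end{lemma}

\begin{proof}
Write $e_i=e(p_i)$. Then $e_{i+1}=a_ie_i+u_ie_{i-1}$, where $u_i$ is a unit and $a_i$ is a unit times $\det(e_{i-1},e_{i+1})$. Also $\rho(g)e_i$ is a unit times $e_{i+N}$. So $\tr\rho(g)$ is a unit times $a_1\cdots a_N$, plus bounded multiples of products of proper subsets of the $a_i$. The trace is a polynomial, so some $a_i$ is bounded.

If $N=1$, or if the crown is a triangle, all the $a_i$ are bounded and we are done. Otherwise $\det(e_{i-1},e_{i+1})$ is bounded and nonzero, hence a unit. Delete the vertices $p_{i+N\Z}$. The remaining sequence has period $N-1$ and its consecutive determinants are units. Induction applies, since each determinant that must be nonzero belongs to a diagonal of the original crown. Each deleted vector is a bounded combination of its two neighbors, which completes the proof.
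\end{proof}

\subsection{Jumps}
For each small $t$, extend scalars from $(\cR,|\cdot|_t)$, on a fixed annulus, to a complete field with value group $\R_{>0}$. By \eqref{eq-trop}, there is a continuous frame $F(x)\in\SL_2$, with columns in $\xi(x^-)$ and $\xi(x^+)$, such that
\begin{equation}\label{eq-frame}
A(x)F(x)=F(Tx)\diag(m(x),m(x)^{-1}),\qquad |m(x)|=e^{\kappa tL(x)}.
\end{equation}
By minimality, the norms of the columns are determined once we ask that the first column at a base point $x_0$ be $e(x_0^-)$.

The ratio of each column to the corresponding generator $e(x^\pm)$ has a log norm that is affine in $t$. To see this, work on a closed subannulus. There, generators of $\xi(x^-)$ can be chosen continuously in $x$, by projecting a generator at a nearby point. Their multipliers are units, and units have affine log norms. The solution $b$ of \eqref{eq-trop} with $b(x_0)=0$ is unique, so it too is affine in $t$. Any two generators differ by a unit. This treats the first column, and the second follows from $\det F=1$.

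The \textit{jump} across a gap $I=(x,x')$ is $J_I=F(x)^{-1}F(x')$. Cosets of an open subgroup $\mathcal U$ of $\SL_2$ are clopen, so
\begin{equation}\label{eq-jumps}
\text{if $J_I\in\mathcal U$ for all gaps $I$ between $x$ and $y$, then }F(x)^{-1}F(y)\in\mathcal U .
\end{equation}

The jump is lower triangular in a forward spike and upper triangular in a backward spike. By \eqref{eq-frame}, the norms of its diagonal entries are constant along a spike. They equal $1$, because $J_I\to1$ along the spike.

The off-diagonal entry is, up to sign, the determinant of the two columns belonging to the unshared endpoints of $x$ and $x'$. These endpoints span a diagonal. By Lemma~\ref{lem-ears}, the log norm $\beta_I$ of this entry is affine in $t$ for the first gap of each spike, once $t$ is small. Propagating by \eqref{eq-frame}, for all small $t$ and all gaps $I$ of the $i$-th spike,
\begin{equation}\label{eq-beta}
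\beta_I(t)=r_i-\sigma_It .
\end{equation}
Here $r_i$ depends only on the spike, and $\sigma_I\to+\infty$ along the spike because $L_n\to\infty$.

\subsection{Zigzags}
The next lemma is the key point.

\begin{lemma}[Zigzags]\label{lem-zigzag}
If the spikes $i$ and $j$ have opposite directions, then $r_i+r_j\leq0$.
\end{lemma}

\begin{proof}
The \textit{row} of a gap $I$ in a spike is the row of $J_I$ containing its nonzero off-diagonal entry. A diagonal matrix $\Delta\in\SL_2$ \textit{balances} $I$ if this entry of $\Delta^{-1}J_I\Delta$ has norm $1$. Put
$$\theta(I,I')=\tfrac12(\beta_{I'}-\beta_I)\qquad\text{or}\qquad\theta(I,I')=\tfrac12(\beta_{I'}+\beta_I),$$
according as the spikes of $I$ and $I'$ have the same or opposite directions. If $\Delta$ and $\Delta'$ balance $I$ and $I'$, a direct computation shows:
\begin{enumerate}
\item[(a)] the off-diagonal entry of $\Delta^{-1}J_{I'}\Delta$ has norm $e^{2\theta(I,I')}$;
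\item[(b)] the diagonal entry of $\Delta^{-1}\Delta'$ in the row of $I'$ has norm $e^{\theta(I,I')}$.
\end{enumerate}

Call a spike $i$ \textit{active} if $r_i+r_j>0$ for some spike $j$ of the opposite direction, and suppose that active spikes exist. Let $I_i$ be the first gap of an active spike. Let $I_i'$ be the nearest gap of a spike, to the right of $I_i$, with $\theta(I_i,I_i')\geq0$.

By \eqref{eq-beta}, only finitely many gaps satisfy this inequality for a given $t$. Any fixed gap of the spike $j$ satisfies it for small $t$, and that spike is dense. So $I_i'$ exists and tends to $I_i$ as $t\to0$. Hence for small $t$, only gaps of spikes lie between $I_i$ and $I_i'$, and $\sigma_{I_i'}>|\sigma_{I_i}|$. Thus the affine function $\theta_i=\theta(I_i,I_i')$ has \textit{negative slope}.

Fix such a $t$ outside the countable set of zeros of the nonconstant functions $\theta(I,I')$. Then $\theta_i(t)>0$, and the gaps $I_i'$ are unchanged when $t$ is perturbed. Also $\theta_i(0)>0$, so the spike containing $I_i'$ is active. We have defined a self-map of the finite set of active spikes. Take a cycle of this map and index it by $i\in\Z/N$, so that $I_i'=T^{n_i}I_{i+1}$ with $n_i\in\Z$. Let $x_i$ be the left side of $I_i$, and put
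$$g=\tau_{n_1}(x_2)\,\tau_{n_2}(x_3)\cdots\tau_{n_N}(x_1).$$

Let $\Delta_i$ balance $I_i$. By \eqref{eq-frame}, $A_{n_i}(x_{i+1})F(x_{i+1})\Delta_{i+1}=F(T^{n_i}x_{i+1})\Delta_i'$, where $\Delta_i'$ balances $I_i'$. So $\rho(g)$ is conjugate to $U_1E_1\cdots U_NE_N$, where
$$U_i=\Delta_i^{-1}F(x_i)^{-1}F(T^{n_i}x_{i+1})\Delta_i,\qquad E_i=\Delta_i^{-1}\Delta_i'.$$

Let $\mathcal U$ be the open subgroup of matrices whose diagonal entries have norm $1$ and whose off-diagonal entries have norm less than $1$. By (a), the choice of $I_i'$, and \eqref{eq-jumps}, we have $U_i\in\Delta_i^{-1}J_{I_i}\Delta_i\,\mathcal U$. So all entries of $U_i$ have norm at most $1$, and both entries in the row of $I_i$ have norm exactly $1$. By (b), the larger entry of $E_i$ lies in the row of $I_{i+1}$ and has norm $e^{\theta_i}>1$.

In the expansion of the trace, the term that uses the larger entry of every $E_i$ therefore has strictly larger norm than all the others. So, near the chosen $t$,
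$$\log|\tr\rho(g)|_t=\theta_1(t)+\dots+\theta_N(t).$$
The right side is strictly decreasing. The left side is nondecreasing, since $\tr\rho(g)$ is a polynomial in $z$. This is a contradiction.
\end{proof}

\begin{proof}[Proof of Prop.~\ref{prop-bounded}]
Multiplying $F$ on the right by a diagonal matrix adds a constant to the forward $r_i$ and subtracts it from the backward ones. By Lemma~\ref{lem-zigzag}, we may thus assume that all $r_i\leq0$.

By \eqref{eq-beta}, the jumps in $\Sigma'$ then have entries of norm at most $1$, except for a fixed finite set of jumps with $\log\|J_I\|=O(t)$. So \eqref{eq-jumps} gives $\log\|F(x)^{-1}F(y)\|=O(t)$ for $x,y\in\Sigma'$. Fix $x\in\Sigma'$. By \eqref{eq-frame}, we get $\log\|F(x)^{-1}\rho(g)F(x)\|=O(t)$ for each generator $g$ of $H$, and hence for each $g\in H$. Let $t\to0$.
\end{proof}

\section{The Trace Field}\label{s-end}

\begin{proof}[Proof of Thm.~\ref{thm-rigid}]
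Let $\mathcal B\subset k_0[s]$ be the $\Qb$-algebra generated by the traces of $\rho(H)$, and let $P\in\mathcal B$ have degree $N$. For any valuation as in \S\ref{s-annuli}, the function $P^d/Q^N$ is analytic on $W\cup\{\infty\}$. By Lemma~\ref{lem-ends} and Prop.~\ref{prop-bounded}, its norm has limit at most $1$ at each of the finitely many ends. By the maximum principle, its value at $\infty$ has norm at most $1$.

This value is an element of $k_0$ that does not depend on the valuation. Every element of $k_0\setminus\Qb$ has a pole at some discrete valuation trivial on $\Qb$. So the value lies in $\Qb$. Hence the leading coefficients of two elements of $\mathcal B$ of equal degree have an algebraic ratio. So the elements of degree at most $N$ form a $\Qb$-vector space of dimension at most $N+1$, and $\mathcal B$ has transcendence degree at most $1$.

Now set $s=0$, which identifies $\FF$ with $\langle b_1,b_2\rangle$. The traces of $\varphi(H)$ generate a field $k_H$ of transcendence degree at most $1$ over $\Qb$. The group $\varphi(H)$ is nonabelian and free, hence irreducible, so its span over $k_H$ is a quaternion algebra. By Tsen's theorem this algebra is split. In particular, it has zero divisors.

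On the other hand, put $x=\tr b_1$, $y=\tr b_2$ and $w=\tr b_1b_2$. The span of $\FF$ over $\Qb(x,y,w)$ contains the algebra above. It is the quaternion algebra with symbol
$$(x^2-4,\ x^2+y^2+w^2-xyw-4);$$
see \cite[\S3.6]{MR}. The second entry is irreducible, and its zero set is the quotient of the torus of diagonal pairs by inversion. The first entry is not a square on this surface, since its square root is the difference of the eigenvalues of $b_1$, which changes sign under inversion. So this quaternion algebra is ramified, and it is a division algebra. This is a contradiction.
\end{proof}

\end{document}
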